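\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\uin}{u^{\rm in}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sH}{\mathsf{H}}

\title[Shape-independent bounds for planar scatterers]{Sharp Shape-Independent Bounds for the Cross Section and the Exterior Resolvent of Planar Scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

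\begin{abstract}
We consider time-harmonic scattering in the plane by an arbitrary compact sound-soft obstacle and a lossless medium whose refractive index is bounded above, both contained in a disc of radius $R$. We assume no regularity and no non-trapping condition, and we exclude no frequency. For wave numbers $k\ge 2/R$, we prove that the total cross section is at most $CkR^2$ for every incident direction, and that the outgoing resolvent obeys the non-trapping estimate at distances $\rho\ge CkR^2$. At smaller distances we bound the resolvent by an exponential with exponent $C(kR)^2\log(2+kR^2/\rho)$. Finite unions of discs show that the cross section bound, the threshold distance and the exponent are all optimal up to constants. The upper bounds follow from a doubling inequality that holds in every planar open set of finite area.

\smallskip
\noindent{\bf Mathematics subject classification (MSC 2020)}: 35P25, 35J05, 35B05, 35B27, 78A45
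\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A resonant body can remove from a wave far more energy than falls on its geometric profile. Antenna theory has long known that a source of fixed size can radiate an arbitrarily narrow beam, at the price of an enormous near field \cite{BdB}. In nanophotonics, several resonances of one particle are aligned in order to enlarge its cross section \cite{RF}. Since the shape of a structure can be designed almost freely, one would like to know what its size alone forbids.

A basic model is the equation
\[
(\Delta+k^2n)u=0\quad\text{in }\R^2\setminus K,\qquad u=0\quad\text{on }K,
\]
where the obstacle $K$ and the support of $n-1$ lie in a disc of radius $R$. It describes sound-soft bodies, and perfectly conducting or dielectric cylinders with the electric field parallel to the axis. With $n=1-W/k^2$ it describes a quantum particle in a potential $W$.

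Two kinds of estimates are known that tolerate strong trapping. First, after an average over $k$, the total cross section is bounded in terms of the size of the scatterer \cite{ES,LV}. Such an average does not see narrow resonances. Second, for a smooth scatterer, trapping causes no loss in the resolvent once the source and the observer are far enough away \cite{Bu02,CV}. The required distance depends on the scatterer. Datchev and Jin found it for a class of radial potentials and asked about more general ones \cite[Question 2]{DJ}. To our knowledge, neither estimate has been available at every frequency with constants independent of the scatterer.

We solve both problems, in this uniform form, in the plane. The two answers involve the same length, the Fresnel distance $kR^2$. The largest possible cross section is comparable to $kR^2$, and so is the distance beyond which the resolvent of every scatterer obeys the non-trapping bound. The reason is topological. A wave that decays very fast away from the scatterer has many lobes of alternating sign. In the plane these lobes cannot be connected across one another, so they must be fed by many separate resonant regions. Each such region has area at least of order $k^{-2}$, and the disc has room for only about $(kR)^2$ of them.

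The paper is arranged as follows. Section \ref{sec:setup} contains the set-up, the main results and a comparison with earlier work. In Section \ref{sec:upper} we derive the upper bounds from a doubling inequality, which is then proved in Section \ref{sec:doubling}. In Section \ref{sec:lower} we construct scatterers for which the bounds are attained. Section \ref{sec:end} lists what remains open. Appendix \ref{app:hankel} collects estimates for Hankel functions, and Appendix \ref{app:hom} contains the homogenization step used in Section \ref{sec:lower}.

\section{Problem set-up and main results}\label{sec:setup}

\subsection{Scatterers and the scattering problem}

We normalize $R=1$. Let $B(x,r)$ be the open disc with center $x$ and radius $r$, and let $B_r:=B(0,r)$. Fix $n_0\ge1$.

\begin{definition}
A \emph{scatterer} is a pair $\sS=(K,n)$, where $K\subset\overline{B_1}$ is a compact set, possibly empty, with connected complement, and $n\in L^\infty(\R^2)$ is real, with $n\le n_0$ everywhere and $n=1$ outside $B_1$.
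\end{definition}

The letters $C,c$ denote positive constants that depend at most on $n_0$. In particular, they depend neither on $K$ nor on a lower bound for $n$.

For $1<r\le\infty$, we call $u$ a \emph{solution for $\sS$ in $B_r$} if $\chi u\in H^1_0(B_r\setminus K)$ for all $\chi\in C_0^\infty(B_r)$ and
\[
(\Delta+k^2n)u=0\qquad\text{in }B_r\setminus K.
\]
Solutions are extended by zero on $K$. For compactly supported $g\in L^2$, let $\mathcal R(k)g$ be the solution of $-(\Delta+k^2n)u=g$ with the same Dirichlet condition and the Sommerfeld radiation condition. It exists and is unique, by Rellich's theorem, unique continuation and the Fredholm alternative.

An \emph{incident wave} is a solution $\uin$ of $(\Delta+k^2)\uin=0$ in some $B_r$, $r>1$. Its \emph{scattered wave} $u^s$ is the unique function that is an outgoing solution of the Helmholtz equation outside $\overline{B_1}$ and makes $\uin+u^s$ a solution for $\sS$ in $B_r$. For $\uin=e^{\ii k\omega\cdot x}$, $|\omega|=1$, we have $u^s=r^{-1/2}e^{\ii kr}(u^\infty(\theta)+o(1))$ in polar coordinates. The \emph{total cross section} is
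\[
\sigma(k,\omega):=\int_0^{2\pi}|u^\infty(\theta)|^2\,d\theta .
\]

\subsection{Multipole expansion and the transition matrix}

For $l\in\Z$, let $J_l$, $Y_l$ and $H_l=J_l+\ii Y_l$ denote the Bessel and Hankel functions of order $|l|$. Put
\[
\sJ_l:=J_l(kr)e^{\ii l\theta},\qquad \sH_l:=H_l(kr)e^{\ii l\theta},\qquad h_l(r):=|H_l(kr)|.
\]
We expand $\uin=\sum a_l\sJ_l$ and, for $r>1$, $u^s=\sum c_l\sH_l$. The \emph{transition matrix} $T$ is defined by $c_l=\sum_mT_{lm}a_m$. For a plane wave,
\begin{equation}\label{eq:sigma}
|a_l|=1\quad\text{for all }l,\qquad \sigma(k,\omega)=\frac4k\sum_l|c_l|^2 .
\end{equation}

Suppose that two solutions for $\sS$ have the expansions $\sum(\alpha_lJ_l+\beta_lY_l)(kr)e^{\ii l\theta}$ and $\sum(\alpha'_lJ_l+\beta'_lY_l)(kr)e^{\ii l\theta}$ just outside $\overline{B_1}$. Since $n$ is real, Green's identity and the Wronskian of $J_l$ and $Y_l$ give
\begin{equation}\label{eq:green}
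\sum_l\big(\alpha_l\overline{\beta_l'}-\beta_l\overline{\alpha_l'}\big)=0 .
\end{equation}
For $\uin+u^s$ we have $\alpha_l=a_l+c_l$ and $\beta_l=\ii c_l$. Pairing this solution with itself, we find
\begin{equation}\label{eq:flux}
\sum_l|c_l|^2=-\operatorname{Re}\sum_la_l\overline{c_l},\qquad\text{and hence}\qquad\|T\|_{\ell^2\to\ell^2}\le1 .
\end{equation}
The free outgoing resolvent $\mathcal R_0(k)$ has the kernel
\begin{equation}\label{eq:graf}
\frac\ii4H_0(k|x-y|)=\frac\ii4\sum_m\sJ_m(x)\sH_{-m}(y),\qquad |x|<|y|.
\end{equation}

\subsection{Main results}

Let $A_\rho:=\{\rho<|x|<2\rho\}$. Norms of resolvents are taken in $L^2(\R^2)$.

\begin{theorem}\label{thm:sigma}
For every scatterer, every $k\ge2$ and every direction $\omega$,
\[
\sigma(k,\omega)\le Ck .
\]
\end{theorem}

\begin{theorem}\label{thm:res}
For every scatterer and every $k\ge2$,
\[
\|\one_{A_\rho}\mathcal R(k)\one_{A_\rho}\|\le
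\begin{cases}
C\rho/k, & \rho\ge Ck,\\[2pt]
\exp\big(Ck^2\log(2+k/\rho)\big), & 3\le\rho\le Ck .
\end{cases}
\]
\end{theorem}

Neither theorem can be improved.

\begin{theorem}\label{thm:sharp}
There are absolute constants $c,k_0>0$ such that the following holds for every $k\ge k_0$.
\begin{enumerate}
\item For every $\omega$, some scatterer has $\sigma(k,\omega)\ge ck$.
\item For every $\rho\in[3,ck]$, some scatterer has
\[
\|\one_{A_\rho}\mathcal R(k)\one_{A_\rho}\|\ge\exp\big(ck^2\log(2+k/\rho)\big).
\]
\end{enumerate}
In both cases one may take $n\equiv1$ and $K$ a finite union of disjoint closed discs. One may instead take $K=\emptyset$ and $n\le1$ smooth.
\end{theorem}

\begin{remark}
By scaling, a scatterer in a disc of radius $R$ satisfies
\[
\sigma(k,\omega)\le C(k^{-1}+kR^2)\qquad\text{for all }k>0 .
\]
When $kR<2$, one simply enlarges the disc. Thus the extremal cross section at high frequency is governed by the area of the disc, whereas the frequency average is governed by its diameter.
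\end{remark}

Both upper bounds come from an estimate of the transition matrix. A convenient form of it is the following.

\begin{theorem}\label{thm:T}
For every scatterer and every $k\ge2$,
\[
|T_{lm}|\le k^{-(|l|+|m|)/10}\qquad\text{whenever }\max\{|l|,|m|\}\ge Ck^2 .
\]
\end{theorem}

\begin{remark}
In computations, multipole series are usually truncated slightly above order $kR$. Theorem \ref{thm:T} gives an order, $C(kR)^2$, that is valid for all shapes. By \eqref{eq:Tsharp} below, no smaller order has this property.
\end{remark}

The central step of the paper is a doubling inequality in which the geometry enters only through the area.

\begin{theorem}\label{thm:doubling}
Let $\Omega\subset\R^2$ be an open set of finite area, let $k>0$, and let $n\in L^\infty(\Omega)$ be real with $n\le n_0$. Let $u\in H^1(\Omega)$ be a real solution of $(\Delta+k^2n)u=0$ such that $(|u|-t_0)_+\in H^1_0(\Omega)$ for some $t_0\ge0$. Suppose that $B(x_0,5b)\subset\Omega$ and that $n=1$ on this disc. Then
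\[
\sup_{B(x_0,2b)}|u|\le\exp\big(C(1+k^2|\Omega|)\big)\,\max\Big\{t_0,\ \sup_{B(x_0,b)}|u|\Big\}.
\]
\end{theorem}

\begin{corollary}\label{cor:eig}
Let $\Omega\subset\R^2$ be any open set of finite area. Let $0\le W\in L^\infty(\Omega)$ vanish on $B(x_0,5b)\subset\Omega$. Every real Dirichlet eigenfunction of $-\Delta+W$ with eigenvalue $\lambda$ satisfies
\[
\sup_{B(x_0,2b)}|u|\le e^{C\lambda|\Omega|}\sup_{B(x_0,b)}|u| ,
\]
where $C$ is absolute. The order $\lambda|\Omega|$ of the exponent is optimal in this class.
\end{corollary}

\subsection{Relation to previous works}

Enss and Simon \cite{ES} bounded energy averages of the cross section in potential scattering. Lakshtanov and Vainberg \cite{LV} obtained averaged bounds for obstacles of arbitrary shape. At a fixed energy, Yafaev \cite{Ya} studied the cross section of $gW$ for one compactly supported $W$ as $g\to\infty$. He showed that it is unbounded if $W$ is radial and has a negative part, and bounded if $W$ is positive and repulsive. In the plane, Theorem \ref{thm:sigma} holds at each energy and is uniform over all nonnegative bounded potentials and all obstacles in a given disc.

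Burq \cite{Bu98} proved the bound $e^{Ck}$ for the cut-off resolvent of a smooth scatterer. The exterior estimate is due to Burq \cite{Bu02} and Cardoso and Vodev \cite{CV}. It has been extended to Lipschitz potentials \cite{GS} and to bounded radial potentials \cite{DGS}. For non-radial bounded potentials, Klopp and Vogel \cite{KV} and Shapiro \cite{Sh} bounded the full cut-off resolvent by $\exp(Ck^{4/3}\log k)$. This is smaller than our bound at $\rho=3$, but its constant depends on $\|n\|_{L^\infty}$ and no obstacle is present. For obstacles, polynomial bounds hold outside an exceptional set of frequencies \cite{LSW}; see \cite{CS} for general compact obstacles. Theorems \ref{thm:res} and \ref{thm:sharp} determine the threshold radius studied in \cite{DJ} for our whole class of scatterers at once.

Doubling inequalities with exponent $C\sqrt\lambda$ go back to Donnelly and Fefferman \cite{DF}; for $C^1$ domains see \cite{LMNN}. Their constants depend on the geometry. Our proof of Theorem \ref{thm:doubling} combines several known ideas. Counting nodal domains by their area is due to Pleijel \cite{Pl}. Cheng \cite{Ch} used planar topology to bound the order of vanishing of an eigenfunction. The reduction to a quasiregular map on discs smaller than the wavelength, and its use to relate growth to sign changes, come from Nadirashvili \cite{Na} and Nazarov, Polterovich and Sodin \cite{NPS}. We also use the length--area method of Ahlfors. The new point is to count components of $\{|u|>t\}$ at every level $t$. A region of rapid growth then plays the role of a zero of high order.

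The examples in Theorem \ref{thm:sharp} are built by choosing a solution first and reading off the potential, a device that goes back to von Neumann and Wigner. We pass from potentials to discs by the method of Cioranescu and Murat \cite{CM}.

\section{Upper bounds for the scattering problem}\label{sec:upper}

In this section we take Theorem \ref{thm:doubling} for granted and deduce Theorems \ref{thm:sigma}, \ref{thm:res} and \ref{thm:T}. Throughout, $k\ge2$.

\subsection{Preliminaries}

Lemma \ref{lem:hankel} gives the following facts for $r\ge1$. The function $h_l(r)$ decreases in $r$ and increases in $|l|$, and
\begin{align}
& h_l(r)\ge c(kr)^{-1/2}\ \text{ for all }l,\qquad h_l(r)\le C(kr)^{-1/2}\ \text{ for }|l|\le kr/2,\label{eq:h1}\\
& h_l(r)\le\big(1+2|l|/(kr)\big)^{|l|},\label{eq:h2}\\
& h_l(r')\le(r/r')^{|l|/4}h_l(r)\quad\text{for }r\le r'\le|l|/(2k).\label{eq:h3}
\end{align}
We also use the estimate of Agmon \cite{Ag}, which after scaling reads
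\begin{equation}\label{eq:free}
\|\one_{A_\rho}\mathcal R_0(k)\one_{A_\rho}\|\le C\rho/k,\qquad k\rho\ge1 .
\end{equation}

\begin{lemma}\label{lem:reverse}
Every solution $u$ for a scatterer in $B_2$ satisfies
\[
\sup_{|x|=5/4}|u|\le e^{Ck^2}\sup_{3/2\le|x|\le7/4}|u| .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is real. Let $t_0$ be the supremum on the right, and let $\Omega=B_{7/4}\setminus K$. Then $(|u|-t_0)_+\in H_0^1(\Omega)$. Put $b=1/50$. On any radial segment from $|x|=13/8$ to $|x|=5/4$, choose equally spaced points $x_0,\dots,x_{19}$. Each disc $B(x_j,5b)$ lies in $B_{7/4}\setminus\overline{B_1}$, and $B(x_{j+1},b)\subset B(x_j,2b)$. Moreover, $|u|\le t_0$ on $B(x_0,b)$. It remains to apply Theorem \ref{thm:doubling} nineteen times.
\end{proof}

\subsection{Estimate of the transition matrix}

\begin{proposition}\label{prop:T}
There is a constant $C_1$ such that
\[
h_l(2)\,|T_{lm}|\,h_m(2)\le k^{C_1k^2}\qquad\text{for all }l,m\in\Z .
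\]
\end{proposition}

\begin{proof}
Take $\uin=h_m(2)\sJ_m$, so that $c_l=T_{lm}h_m(2)$. Let
\[
X(r):=\Big(\sum_l|c_l|^2h_l(r)^2\Big)^{1/2}
\]
be the quadratic mean of $u^s$ on $\partial B_r$. It decreases in $r$, so it suffices to bound $X(5/4)$.

\emph{Step 1}. By \eqref{eq:graf}, $\sJ_m(x)H_m(2k)$ is a Fourier coefficient of $y\mapsto H_0(k|x-y|)$ on $|y|=2$. Hence $|\uin|\le C$ on $B_{7/4}$. The interior estimate on discs of radius $1/(8k)$ gives $|u^s|\le CkX(11/8)$ for $3/2\le|x|\le7/4$. Lemma \ref{lem:reverse}, applied to $\uin+u^s$, now yields
\[
X(5/4)\le e^{C_2k^2}\big(X(11/8)+1\big).
\]

\emph{Step 2}. Choose an integer $L$ with $4k\le L\le Ck^2$ and $e^{C_2k^2}(10/11)^{L/4}\le1/2$. We split the sum at $|l|=L$ and use \eqref{eq:h3} for the high modes:
\[
X(11/8)\le h_L(1)\|c\|_{\ell^2}+(10/11)^{L/4}X(5/4).
\]
By \eqref{eq:h2}, $h_L(1)\le k^{Ck^2}$. Together with Step 1, this gives
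\[
X(5/4)\le k^{Ck^2}\big(\|c\|_{\ell^2}+1\big).
\]

\emph{Step 3}. By \eqref{eq:flux}, $\|c\|_{\ell^2}^2\le|c_m|h_m(2)\le X(5/4)$. Therefore $X(5/4)\le k^{Ck^2}(X(5/4)^{1/2}+1)$, and the claim follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:T} and \ref{thm:sigma}: the cross section}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Let $p=\max\{|l|,|m|\}\ge4k^2$. By \eqref{eq:h3} and \eqref{eq:h1},
\[
h_p(2)\ge k^{p/4}h_p(2k)\ge ck^{p/4-1}.
\]
The other Hankel factor in Proposition \ref{prop:T} is at least $ck^{-1/2}$. Thus $|T_{lm}|\le Ck^{C_1k^2+2-p/4}$. This is at most $k^{-p/5}$ when $p\ge Ck^2$, and $2p\ge|l|+|m|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
Let $L=Ck^2$ be the threshold in Theorem \ref{thm:T}. Write $T=T'+T''$, where $T'$ is the block $|l|,|m|\le L$. For a plane wave, \eqref{eq:flux} gives $\|T'a\|_{\ell^2}\le(2L+1)^{1/2}$. By Theorem \ref{thm:T}, $\|T''a\|_{\ell^2}\le\sum|T''_{lm}|\le C$. Hence $\|c\|^2_{\ell^2}\le Ck^2$, and we conclude by \eqref{eq:sigma}.
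\end{proof}

\subsection{Proof of Theorem \ref{thm:res}: the exterior resolvent}

Let $\rho\ge3$, and let $g$ be supported in $\overline{A_\rho}$. Then $\mathcal R(k)g-\mathcal R_0(k)g$ is the scattered wave of $\uin=\mathcal R_0(k)g$. By \eqref{eq:graf},
\begin{equation}\label{eq:am}
a_m=\frac\ii4\int g\,\sH_{-m}\,dx .
\end{equation}
The functions $\sH_l$ are orthogonal in $L^2(A_\rho)$, with norms $D_l\le4\rho\,h_l(\rho)$. In view of \eqref{eq:free}, it suffices to estimate the norm of $DTD$ on $\ell^2$, where $D=\operatorname{diag}(D_l)$.

Put $q_l:=h_l(\rho)/h_l(2)\le1$. By \eqref{eq:h3}, $q_l\le(2/3)^{|l|/4}$ for $|l|\ge6k$. Using also Proposition \ref{prop:T}, we get
\begin{equation}\label{eq:entries}
D_l|T_{lm}|D_m\le16\rho^2k^{C_1k^2}q_lq_m,\qquad\sum_lq_l\le Ck .
\end{equation}

\emph{Step 1}. Suppose that $\rho\le2\sqrt k$. Summing all entries gives $\|DTD\|\le k^{Ck^2}$. This is the required bound, because $2+k/\rho\ge k^{1/4}$.

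\emph{Step 2}. Suppose that $\rho>2\sqrt k$. By \eqref{eq:h3}, $q_l\le k^{-|l|/8}$ for $|l|\ge4k^2$. Let $L$ be the integer part of $\max\{C_3k^2,k\rho/2\}$, so that $k,\rho\le L+1$. By \eqref{eq:entries}, the entries of $DTD$ with $\max\{|l|,|m|\}>L$ have total size at most
\[
CL^3k^{C_1k^2-L/8}.
\]
We fix $C_3$ so large that this is at most $1$. By \eqref{eq:flux}, the remaining block has norm at most $16\rho^2h_L(\rho)^2$.

If $\rho\ge2C_3k$, then $L\le k\rho/2$, and \eqref{eq:h1} bounds this quantity by $C\rho/k$. Otherwise $L\le C_3k^2$, and \eqref{eq:h2} bounds it by
\[
Ck^2(1+2C_3k/\rho)^{2C_3k^2}\le\exp\big(Ck^2\log(2+k/\rho)\big).
\]
This proves Theorem \ref{thm:res}.\qed

\section{Doubling inequality in arbitrary open sets}\label{sec:doubling}

This section is independent of Section \ref{sec:upper}. We use the notation of Theorem \ref{thm:doubling}. Note that $u$ is continuous in $\Omega$ and analytic in $B(x_0,5b)$.

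\subsection{Peaks and combs}

For $t>t_0$, a \emph{peak at level $t$} is a connected component $G$ of $\{|u|>t\}$ with $\sup_G|u|\ge2t$. Let $N(t)$ be the number of peaks.

\begin{lemma}\label{lem:area}
For every $t>t_0$ we have $N(t)\le N:=n_0k^2|\Omega|/(2\pi)$.
\end{lemma}

\begin{proof}
Let $G$ be a peak, say with $u>0$. The function $(|u|-t)_+$ is continuous and belongs to $H^1_0(\Omega)$, and $G$ is a component of its positivity set. Hence $u-t\in H^1_0(G)$. Moreover, $-\Delta(u-t)\le n_0k^2u$ in $G$.

By Talenti's comparison theorem \cite{Ta}, the Dirichlet Green operator of $G$ maps $L^2$ into $L^\infty$, and its norm on $L^\infty$ is at most $|G|/(4\pi)$. By the maximum principle, $t_1:=\sup_Gu$ is therefore finite, and
\[
t_1/2\le t_1-t\le n_0k^2t_1|G|/(4\pi).
\]
Thus $|G|\ge2\pi/(n_0k^2)$. Distinct peaks are disjoint, and the lemma follows.
\end{proof}

\begin{definition}
A \emph{comb of order $\nu$ at level $t$} consists of a smooth simple arc in $\{|u|<t\}$, called the spine, and $2\nu$ pairwise disjoint smooth simple arcs in $\Omega$, called the teeth, such that:
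\begin{enumerate}
\item the teeth leave the spine transversally at interior points, all on the same side, and do not meet it again;
\item $u$ has a strict sign on each tooth, and these signs alternate along the spine;
\item $|u|\ge2t$ at the far end of each tooth.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:euler}
If there are pairwise disjoint combs of orders $\nu_1,\dots,\nu_p$ at a level $t>t_0$, then $\sum_i(\nu_i-1)\le N(t)$.
\end{lemma}

\begin{proof}
The far end of each tooth lies in a peak. In every peak that contains such ends, choose a polygonal tree through all of them. These trees are disjoint from each other and from the spines. Cut each tooth at the first point where it meets one of the trees. The sign of $u$ on that tree is the sign of the tooth.

Now contract each tree and each spine to a point. We obtain a bipartite plane multigraph with at most $N(t)+p$ vertices and $2\sum\nu_i$ edges. Around a spine vertex, consecutive edges lead to trees of opposite signs, hence to different vertices. Therefore no face has a boundary walk of length two. In each connected component every face thus has length at least four, and Euler's formula gives $e\le2v-4$ for its numbers of edges and vertices. Summing over the components, we get $2\sum\nu_i\le2(N(t)+p)$.
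\end{proof}

\subsection{Rapid growth produces combs}

\begin{lemma}\label{lem:comb}
Let $k\delta\le1/10$, and let $u\not\equiv0$ be a real solution of $(\Delta+k^2)u=0$ in $B(p,6\delta)$. Let $|p'-p|\le\delta$, and suppose that
\[
\alpha:=\log\sup_{B(p,2\delta)}|u|<\alpha':=\log\sup_{B(p',2\delta)}|u| .
\]
Then there is a measurable function $\nu:(\alpha,\alpha')\to\{1,2,\dots\}$ with
\[
\int_\alpha^{\alpha'}\frac{ds}{\nu(s)}\le C,
\]
such that $B(p,5\delta)$ contains a comb of order $\nu(s)$ at level $e^s$ for almost every $s$ with $\nu(s)\ge2$.
\end{lemma}

\begin{proof}
By scaling we assume that $p=0$, $\delta=1$ and $k\le1/10$. The proof has four steps.

\emph{Step 1: a quasiregular map.} Let $\mu(x)=\cos(kx_1)$, so that $\mu>0$ and $1/2\le\mu^2\le1$ in $B_6$. The function $U=u/\mu$ satisfies $\nabla\cdot(\mu^2\nabla U)=0$. Define $V$ and $f$ by
\[
\nabla V=\mu^2(-\partial_2U,\partial_1U),\qquad V(0)=0,\qquad f=U+\ii V .
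\]
The differential of $f$ has the singular values $|\nabla U|$ and $\mu^2|\nabla U|$, and its determinant is $\mu^2|\nabla U|^2$. Thus $f$ is smooth and quasiregular. In particular it is open, unless it is constant \cite[Chapter 5]{AIM}.

At a critical point of $f$ the whole differential vanishes. We apply Sard's theorem to $|f|^2$ and to local branches of $\arg f$. It shows that almost every circle about $0$ and almost every open ray from $0$ contain no critical value. We call such circles and rays regular.

By the interior gradient estimate, $|f|\le e^{\alpha+C_4}$ in $B_1$. For $s\le\alpha+C_4+1$ we put $\nu(s)=1$. From now on let $\alpha+C_4+1<s<\alpha'$, put $\tau=e^s/2$, and assume that the circle of radius $\tau$ is regular. Then $|f|<\tau$ in $B_1$, while $|f(z)|>\tau$ for some $z\in B_3$.

\emph{Step 2: the spine.} Let $y$ be the first point of the segment $[0,z]$ at which $|f|=\tau$. Let $\Gamma$ be the component of $\{|f|=\tau\}$ through $y$. Either $\Gamma$ leaves every compact subset of $B_6$, or it is a Jordan curve. In the second case $|f|<\tau$ inside $\Gamma$, since $f$ is open. Near $y$, the set $\{|f|<\tau\}$ is then exactly the inner side of $\Gamma$. So the connected set $B_1\cup[0,y)$ lies inside $\Gamma$, and $\Gamma$ has length at least $2\pi$. In both cases $\Gamma$ contains a simple arc $\gamma\subset B_4$ of length one.

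Along $\gamma$, a continuous branch of $\arg f$ is strictly monotone, with speed at least $|\nabla U|/(2\tau)$. Let $\Theta$ be its total increment. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:winding}
\Theta\ge\frac1{2E(s)},\qquad\text{where}\quad E(s):=\int_{\{|f|=\tau\}\cap B_4}\frac{|f|}{|\nabla U|}\,d\mathcal H^1 .
\end{equation}
Since $|\nabla\log|f||\le|\nabla U|/|f|$, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int E(s)\,ds\le|B_4| .
\end{equation}

\emph{Step 3: the teeth.} Parametrize the interior of $\gamma$ by $\varphi=\arg f\in I$, where $I$ is an open interval of length $\Theta$. Let $x_\varphi(r)$, $r\ge\tau$, be the lift defined by
\[
f(x_\varphi(r))=re^{\ii\varphi},\qquad x_\varphi(\tau)=\gamma(\varphi).
\]
If the ray with angle $\varphi$ is regular, there are two possibilities. Either the lift exists and stays in $B_5$ for $\tau\le r\le10\tau$, and we call $\varphi$ \emph{short}. Or it reaches $\partial B_5$ for some $r\le10\tau$, and we call $\varphi$ \emph{long}.

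Let $O\subset I\times(\tau,10\tau)$ be the open set of pairs $(\varphi,r)$ for which the lift exists up to $r$ within $B_5\cap\{\nabla U\ne0\}$. The map $(\varphi,r)\mapsto x_\varphi(r)$ is injective on $O$. Indeed, two lifts that meet do so at the same $r$ and cover the same ray. By uniqueness of lifts they start at the same point of $\gamma$. The change of variables formula therefore gives
\[
\iint_O\frac{r\,dr\,d\varphi}{\mu^2|\nabla U|^2}\le25\pi .
\]
A long lift has length at least one. Integrating along it, we obtain
\[
1\le\Big(\int\frac{dr}{\mu^2|\nabla U|}\Big)^2\le2\log10\int\frac{r\,dr}{\mu^2|\nabla U|^2}.
\]
Hence the long angles form a set of measure at most $50\pi\log10$.

\emph{Step 4: the comb.} For at least $\Theta/(2\pi)-2$ integers $j$, the interval $I$ contains both windows
\[
|\varphi-2\pi j|\le\pi/4\qquad\text{and}\qquad|\varphi-2\pi j-\pi|\le\pi/4 .
\]
By Step 3, at most $100\log10<231$ windows contain no short angle. Thus, for at least $\Theta/(2\pi)-233$ values of $j$, we can pick a short angle in both windows. We take the corresponding lifts as teeth.

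The teeth are disjoint, and they leave $\gamma$ transversally on the side where $|f|>\tau$. On a tooth we have $u=\mu r\cos\varphi$. So the signs alternate, and $|u|\ge5\tau>2e^s$ at the far ends. On $\gamma$ we have $|u|\le\tau<e^s$. Put
\[
\nu(s):=\max\Big\{1,\ \Big\lfloor\frac1{4\pi E(s)}\Big\rfloor-233\Big\}.
\]
By \eqref{eq:winding}, we obtain a comb of order $\nu(s)$ whenever $\nu(s)\ge2$. Finally, $1/\nu(s)\le CE(s)$, and \eqref{eq:coarea} gives the integral bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:doubling}}

We may assume that $u\not\equiv0$ in $B(x_0,5b)$. Let $x_1$ be a maximum point of $|u|$ on $\overline{B(x_0,2b)}$. We may also assume that $d:=|x_1-x_0|\ge b$. Put
\[
P=\lceil kb\rceil,\qquad\delta=\frac b{100P}.
\]

\emph{Step 1}. Divide $[d-b/2,d+b/2]$ into $P$ equal intervals. In the left half of the $i$-th interval, choose $r_i$ with
\[
|J_0(kr_i)|\ge cP^{-1/2}.
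\]
This is possible. If $kb\le1/2$, then $kr_i\le5/4$ and $J_0(kr_i)\ge1/2$. Otherwise $kr$ ranges over an interval of length at least $1/4$ in $[0,3P]$, and we use the analyticity of $J_0$ and its asymptotics at infinity.

The circles $\Sigma_i=\partial B(x_1,r_i)$ lie in $\overline{B(x_0,9b/2)}$, meet $\overline{B(x_0,b/2)}$, and are at least $50\delta$ apart. The mean of $u$ over $\Sigma_i$ is $J_0(kr_i)u(x_1)$. Define
\[
s_0:=\log\max\Big\{t_0,\sup_{B(x_0,b)}|u|\Big\},\qquad s_1:=\log\big(cP^{-1/2}|u(x_1)|\big).
\]
Then every $\Sigma_i$ contains a point where $|u|\ge e^{s_1}$. Since $P\le2+k^2|\Omega|$, it suffices to prove
\begin{equation}\label{eq:goal}
s_1-s_0\le C(N+P).
\end{equation}

\emph{Step 2}. Fix $i$. Choose points $p_0,\dots,p_J$ on $\Sigma_i$ with
\[
|p_0-x_0|\le b/2,\qquad|u(p_J)|\ge e^{s_1},\qquad|p_j-p_{j-1}|\le\delta,\qquad J\le CP .
\]
Let $\alpha_j=\log\sup_{B(p_j,2\delta)}|u|$, so that $\alpha_0\le s_0$ and $\alpha_J\ge s_1$. For $s\in(s_0,s_1)$, let $j$ be the first index with $\alpha_j>s$. Let $\nu_i(s)$ be the number given by Lemma \ref{lem:comb} for the pair $p_{j-1},p_j$. This defines $\nu_i$ almost everywhere, and
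\begin{equation}\label{eq:onecircle}
\int_{s_0}^{s_1}\frac{ds}{\nu_i(s)}\le CJ\le CP .
\end{equation}

\emph{Step 3}. The comb obtained from $\Sigma_i$ lies within distance $5\delta$ of $\Sigma_i$. At a given level, combs from different circles are therefore disjoint. Lemmas \ref{lem:area} and \ref{lem:euler} give $\sum_i\nu_i(s)\le N+P$ for almost every $s\in(s_0,s_1)$. By the Cauchy--Schwarz inequality,
\[
\sum_{i=1}^P\frac1{\nu_i(s)}\ge\frac{P^2}{N+P}.
\]
Integrating in $s$ and using \eqref{eq:onecircle}, we obtain \eqref{eq:goal}.\qed

\section{Optimality of the bounds}\label{sec:lower}

Throughout this section $k\ge100$, and $\ell$ is the largest even integer not exceeding $10^{-3}k^2$. Thus $\ell\ge5\cdot10^{-4}k^2$.

\subsection{Scatterers with a prescribed exterior solution}

\begin{proposition}\label{prop:ext}
Let $\psi_0\not\equiv0$ be a real solution of $(\Delta+k^2)\psi_0=0$ in $\R^2\setminus\{0\}$ that is a trigonometric polynomial of degree at most $\ell$ in $\theta$. Then there is a scatterer $(K,n)$ such that:
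\begin{enumerate}
\item $K$ is a finite union of disjoint smooth arcs in $B_{1/2}$;
\item $n\le1$, and $n=1$ outside $B_{1/2}$;
\item some solution $\psi$ for $(K,n)$ in $\R^2$ equals $\psi_0$ outside $B_{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the chambers.} The singular points of the nodal set of $\psi_0$ are isolated. By Sard's theorem we can therefore choose $r_2\in(1/4,1/2)$ such that $\psi_0|_{\partial B_{r_2}}$ has only simple zeros. Their number is $2p$, with $0\le p\le\ell$. Take $r_0\in(1/4,r_2)$ close to $r_2$. In $r_0\le r\le r_2$, the nodal set then consists of $2p$ disjoint smooth arcs, transversal to the circles.

Number these arcs cyclically. Inside $B_{r_0}$, join the first to the second, the third to the fourth, and so on. This can be done so that we obtain $p$ disjoint smooth arcs. Let $K$ be their union, which has connected complement. It divides $B_{r_2}$ into domains $\Omega_0,\dots,\Omega_p$, and $\psi_0$ has a constant sign $\epsilon_j$ on $\Omega_j\setminus B_{r_0}$.

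The disc $B_{1/4}$ contains a square of side $1/3$. Hence it contains $\lfloor k/21\rfloor^2\ge\ell+1$ disjoint closed discs of radius $3/k$. Choose a small closed disc in each $\Omega_j\cap B_{r_0}$. Some compactly supported diffeomorphism of $B_{r_0}$ maps these onto $p+1$ of the discs of radius $3/k$. After applying it to $K$, we may assume that every $\Omega_j$ contains a disc of radius $3/k$. The first zero of $J_0$ is less than $3$, so the first Dirichlet eigenvalue $\lambda_j$ of $\Omega_j$ satisfies $\lambda_j<k^2$.

\emph{Step 2: the ground states.} Let $\phi_j>0$ be the first eigenfunction of $\Omega_j$. This domain is a curvilinear polygon whose corners lie on $\partial B_{r_2}$ and have angles less than $\pi$. Hence $\phi_j\in C^1(\overline{\Omega_j})$ \cite[Chapter 5]{Gr}, and $\nabla\phi_j=0$ at the corners. Away from the corners, $\phi_j$ is smooth up to the boundary and has nonzero normal derivative.

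For $M>0$, consider
\[
\xi:=M\phi_j/|\psi_0|\qquad\text{on }\Omega_j\cap\{r_0<r<r_2\}.
\]
By the properties just listed, $\xi$ is smooth and positive up to $K$, and $\xi\to0$ uniformly as $r\to r_2$. Fix $r_1\in(r_0,r_2)$, and take $M$ so large that $\xi>2$ near $r=r_1$.

\emph{Step 3: gluing.} Let $F$ be a smooth convex function with $F(\xi)=1$ for $\xi\le1/2$ and $F(\xi)=\xi$ for $\xi\ge2$. Define $\psi=0$ on $K$, and
\[
\psi=\begin{cases}
\epsilon_jM\phi_j&\text{in }\Omega_j\cap B_{r_1},\\
\psi_0F(\xi)&\text{in }\Omega_j\setminus B_{r_1},\\
\psi_0&\text{outside }B_{r_2}.
\end{cases}
\]
This function is locally Lipschitz, and it is smooth off $K$. A direct computation gives $(\Delta+k^2n)\psi=0$ off $K$. Here $n=\lambda_j/k^2$ in $\Omega_j\cap B_{r_1}$, $n=1$ outside $B_{r_2}$, and
\[
k^2(1-n)=\frac{(k^2-\lambda_j)\,\xi F'(\xi)+F''(\xi)|\nabla\xi|^2}{F(\xi)}\qquad\text{in }\Omega_j\setminus B_{r_1}.
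\]
The right-hand side is nonnegative. It vanishes for $r$ near $r_2$, and is therefore bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}: lower bounds}

Apply Proposition \ref{prop:ext} to a real function of the form $\psi_0=\sum_{|l|\le\ell}y_lY_l(kr)e^{\ii l\theta}$. For any incident wave, \eqref{eq:green} applied to $\uin+u^s$ and $\psi$ gives
\begin{equation}\label{eq:resonant}
\sum_lc_l\overline{y_l}=-\sum_la_l\overline{y_l}.
\end{equation}

\emph{Step 1}. By rotation we may take $\omega=(1,0)$, so that $a_l=\ii^{|l|}$. Let $y_l=(-1)^{l/2}$ for even $l$ with $|l|\le\ell$, and $y_l=0$ otherwise. The right-hand side of \eqref{eq:resonant} is $-(\ell+1)$, and $\|y\|^2_{\ell^2}=\ell+1$. Hence $\sum_{|l|\le\ell}|c_l|^2\ge\ell+1$. By \eqref{eq:sigma},
\[
\sigma(k,\omega)\ge4(\ell+1)/k\ge k/500 .
\]

\emph{Step 2}. Now take $\psi_0=Y_\ell(kr)\cos\ell\theta$. Then \eqref{eq:resonant} becomes
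\begin{equation}\label{eq:Tsharp}
c_\ell+c_{-\ell}=-(a_\ell+a_{-\ell}),\qquad\text{so that}\qquad T_{\ell,\ell}+T_{-\ell,\ell}=-1 .
\end{equation}
Let $3\le\rho\le10^{-8}k$ and $g=\one_{A_\rho}\overline{H_\ell(kr)}\cos\ell\theta$. For $\uin=\mathcal R_0(k)g$, formula \eqref{eq:am} gives $a_{\pm\ell}=\frac\ii4\|g\|^2$. Therefore
\[
\int g\,u^s\,dx=(c_\ell+c_{-\ell})\|g\|^2=-\frac\ii2\|g\|^4 .
\]
With \eqref{eq:free}, this implies $\|\one_{A_\rho}\mathcal R(k)\one_{A_\rho}\|\ge\frac12\|g\|^2-C$.

We have $\ell/(4k\rho)\ge(k/\rho)^{1/2}$. Using \eqref{eq:h3} with $r=2\rho$ and $r'=\ell/(2k)$, and then \eqref{eq:h1}, we get
\[
\|g\|^2\ge h_\ell(2\rho)^2\ge ck^{-2}(k/\rho)^{\ell/4}.
\]
For large $k$ this gives the bound in (2).

\emph{Step 3}. Each of the two lower bounds uses only one incident wave, defined in $B_3$, and finitely many of the coefficients $c_l$. By Lemma \ref{lem:approx}, they persist with a smaller constant for suitable smooth media, and for suitable finite unions of discs.\qed

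\subsection{Proof of Corollary \ref{cor:eig}}

The inequality is Theorem \ref{thm:doubling} with $k^2=\lambda$, $n=1-W/\lambda$, $n_0=1$ and $t_0=0$. Here we use that $\lambda|\Omega|\ge1$, by the Faber--Krahn inequality.

For optimality, let $k$ be so large that $\ell\ge4k$. Apply Proposition \ref{prop:ext} to a nonzero solution $\psi_0=Z(r)\cos\ell\theta$ with $Z(3)=0$. Then $\psi$ is a Dirichlet eigenfunction on $\Omega=B_3\setminus K$, with $W=k^2(1-n)$ and $\lambda=k^2$. We have
\[
(r\partial_r)^2Z=(\ell^2-k^2r^2)Z,\qquad\ell^2-k^2r^2\ge\ell^2/4\quad\text{for }r\le3 .
\]
By comparison, $r^{\ell/2}|Z(r)|$ decreases on $(0,3)$. For $x_0=(2,0)$ and $b=1/10$, the ratio of the two suprema is $|Z(1.8)/Z(1.9)|\ge(19/18)^{\ell/2}\ge e^{c\lambda|\Omega|}$.\qed

\section{Concluding remarks}\label{sec:end}

We have determined, up to constants, the largest cross section, the multipole order and the threshold distance for planar scatterers of a given size, as well as the growth exponent of the exterior resolvent. Some questions are not answered here. The scatterers in Theorem \ref{thm:sharp} depend on $k$, so we do not decide whether each fixed rough scatterer has a threshold radius that stays bounded as $k\to\infty$. We do not claim that the bounds are optimal for media with a two-sided bound on $n$ and no obstacle. Finally, Lemma \ref{lem:area} uses the Dirichlet condition and Lemma \ref{lem:euler} uses planarity, so the proof covers neither sound-hard obstacles nor higher dimensions.

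\appendix

\section{Estimates for Hankel functions}\label{app:hankel}

\begin{lemma}\label{lem:hankel}
For integers $l\ge0$ and $x\ge1$, let $M_l(x)=|H_l(x)|$.
\begin{enumerate}
\item $M_l(x)$ decreases in $x$ and increases in $l$. Moreover, $M_l(x)\ge cx^{-1/2}$, and $M_l(x)\le Cx^{-1/2}$ if $l\le x/2$.
\item $M_l(x)\le(1+2l/x)^l$.
\item $x^{l/4}M_l(x)$ decreases on $1\le x\le l/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) consists of standard consequences of Nicholson's formula \cite[\S\S13.73--13.74]{Wa}. The recurrence $H_{j+1}=(2j/x)H_j-H_{j-1}$ and part (1) give $M_{j+1}\le(1+2j/x)M_j$ for $j\ge1$. Since $M_0(x)\le M_1(x)\le M_1(1)<1$, this proves (2).

In (3) we have $l\ge2$. Put $y(t)=M_l(e^t)$. Since $y$ is the modulus of a nonvanishing solution of $w''=(l^2-e^{2t})w$, it satisfies $y''\ge(l^2-e^{2t})y$. Let $\beta=3l/5$ and $t_1=\log(4l/5)$. For $t\le t_1$, the function $z=-y'/y\ge0$ then satisfies $z'\le z^2-\beta^2$. By comparison,
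\[
z(t)\ge\beta\tanh\big(\beta(t_1-t)\big).
\]
If $e^t\le l/2$, then $\beta(t_1-t)\ge\frac65\log\frac85$, and the hyperbolic tangent exceeds $1/2$. Hence $z\ge l/4$, which is (3).
\end{proof}

\section{Approximation by smooth media and by small discs}\label{app:hom}

Here $k$ is fixed and all scatterers satisfy $n\le1$. We write $\sS_j\to\sS$ if the following holds: whenever solutions $u_j$ for $\sS_j$ in $B_2$ converge weakly in $H^1_{\rm loc}(B_2)$ along a subsequence, the limit is a solution for $\sS$.

\begin{lemma}\label{lem:stab}
Let $\sS_j\to\sS$, and fix an incident wave defined in $B_3$. Then each coefficient $c_l$ for $\sS_j$ converges to the corresponding coefficient for $\sS$.
\end{lemma}

\begin{proof}
Let $m_j=\|u_j^s\|_{L^2(B_2)}$, and suppose first that $m_j$ is bounded. Since $n_j\le1$, Caccioppoli's inequality bounds the total fields in $H^1_{\rm loc}(B_2)$. Pass to a weakly convergent subsequence. By Green's representation on $\partial B_{3/2}$, the functions $u_j^s$ also converge locally uniformly outside $\overline{B_{3/2}}$, to an outgoing solution. In particular they converge strongly in $L^2(B_2)$. The limit is the scattered wave for $\sS$, and its uniqueness gives the claim.

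If $m_j\to\infty$ along a subsequence, we apply the same argument after dividing by $m_j$. It produces a scattered wave for $\sS$ with zero incident wave and norm one in $L^2(B_2)$. This contradicts uniqueness.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $(K,n)$ be a scatterer given by Proposition \ref{prop:ext}, and fix an incident wave defined in $B_3$. Any finitely many coefficients $c_l$ can be approximated arbitrarily well by those of a scatterer $(\emptyset,\tilde n)$ with smooth $\tilde n\le1$. The same is true for scatterers $(\tilde K,1)$, where $\tilde K$ is a finite union of disjoint closed discs.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:stab}, it suffices to construct two successive approximations.

\emph{Step 1}. Let $\chi_j$ be a smooth function with values in $[0,1]$ that equals $1$ on the $1/j$-neighborhood $K_j$ of $K$ and vanishes outside the $2/j$-neighborhood. Let $W_j$ be the sum of $j^2\chi_j$ and the mollification of $k^2(1-n)$ at scale $1/j$. For large $j$ we have $0\le W_j\in C_0^\infty(B_{3/4})$. We claim that $(\emptyset,1-W_j/k^2)\to(K,n)$.

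Let solutions $u_j$ converge weakly to $u$. Off $K$ we can pass to the limit in the equation. Caccioppoli's inequality bounds $\int W_j|u_j|^2$ uniformly in $j$. By the trace inequality,
\[
\int_K|u_j|^2\,d\mathcal H^1\le C_K\int_{K_j}\big(j|u_j|^2+j^{-1}|\nabla u_j|^2\big)\,dx\to0 .
\]
Thus $u$ has zero trace on the smooth arcs that form $K$, which is the Dirichlet condition.

\emph{Step 2}. Let $0\le W\in C_0^\infty(B_{3/4})$. Following \cite{CM}, let $K^\varepsilon$ be the union of the closed discs with centers $z\in\varepsilon\Z^2\cap\{W>0\}$ and radii
\[
r_z=\frac\varepsilon2\exp\Big(-\frac{2\pi}{\varepsilon^2W(z)}\Big).
\]
We claim that $(K^\varepsilon,1)\to(\emptyset,1-W/k^2)$ as $\varepsilon\to0$. Define
\[
\eta_\varepsilon(x)=\frac{\varepsilon^2W(z)}{2\pi}\log\frac{|x-z|}{r_z}\qquad\text{for }r_z<|x-z|<\varepsilon/2,
\]
with $\eta_\varepsilon=0$ on $K^\varepsilon$ and $\eta_\varepsilon=1$ elsewhere. Then $\int|\nabla\eta_\varepsilon|^2=\sum_z\varepsilon^2W(z)$ is bounded, and $\eta_\varepsilon\rightharpoonup1$ in $H^1(B_2)$.

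Let $v\in H^1_0(B_2\setminus K^\varepsilon)$, and let $v_z$ be its mean over $\partial B(z,\varepsilon/2)$. Integration by parts, followed by the Poincar\'e and trace inequalities in each cell, gives
\[
\int\nabla\eta_\varepsilon\cdot\nabla v\,dx=\sum_z\varepsilon^2W(z)v_z=\int Wv\,dx+O\big(\varepsilon\|v\|_{H^1}\big).
\]
Suppose that solutions $u_\varepsilon$ converge weakly to $u$. We test their equations with $\eta_\varepsilon\zeta$, where $\zeta\in C_0^\infty(B_2)$:
\[
\int\Big(\eta_\varepsilon\nabla u_\varepsilon\cdot\nabla\zeta+\nabla\eta_\varepsilon\cdot\nabla(\zeta u_\varepsilon)-u_\varepsilon\nabla\eta_\varepsilon\cdot\nabla\zeta\Big)\,dx=k^2\int\eta_\varepsilon u_\varepsilon\zeta\,dx .
\]
In the limit we obtain $\int(\nabla u\cdot\nabla\zeta+Wu\zeta)\,dx=k^2\int u\zeta\,dx$, which proves the claim.
\end{proof}

\end{document}
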